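\documentclass[11pt,twoside]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Ph}{\mathbf{Ph}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
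\newcommand{\ra}{\rightarrow}
\newcommand{\xra}{\xrightarrow}
\newcommand{\ep}{\varepsilon}

\title{\bf Phantom Ideals and Margolis' Uniqueness Conjecture
\thanks{2020 Mathematics Subject Classification: 18G80, 55P42, 18G25, 16E45.}
\thanks{Keywords: Phantom ideals; Compactly generated triangulated categories; Margolis' conjecture;
Brown--Comenetz duality; Toda brackets.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip=16pt
\maketitle

\begin{abstract}
Margolis conjectured that the stable homotopy category is determined by the finite spectra.
This is known modulo the phantom ideal. We study what happens when the phantom ideal is kept.
Assuming no enhancement, we prove that in any compactly generated triangulated category whose compact
objects are the finite spectra, the bounded below objects with countable torsion homotopy groups form
the same triangulated category as in topology. The same holds for the $H\mathbb{F}_p$-local and the
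$K(n)$-local objects with countable homology. We then show that the analogue of the conjecture for other
categories of compact objects is false. There are infinitely many connective dg algebras with countable
cohomology whose perfect derived categories are triangle equivalent and whose derived categories are
pairwise inequivalent. There are also two inequivalent monogenic Brown categories whose finite objects are
equivalent as tensor triangulated categories.
\end{abstract}

\section{Introduction}

Phantom morphisms were discovered in algebraic topology \cite{AW}. They later became a tool in modular
representation theory \cite{BG} and in the theory of purity for triangulated categories \cite{Be,Kr}.
They are the basic example for the ideal approximation theory of Fu, Guil Asensio, Herzog and Torrecillas
\cite{FGHT}, which was carried over to triangulated categories by Breaz and Modoi \cite{BM} and to
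extriangulated categories by Zhao and Huang \cite{ZH}. In particular, it is proved in \cite{ZH} that, given
enough projectives and injectives, the special precovering ideals are exactly the phantom ideals of the
subfunctors of the extension functor with enough special injective morphisms. These results describe a
phantom ideal inside a given category. An older problem goes in the other direction: can the category itself
be recovered from the objects which do not see the phantom morphisms?

Let $\T$ be a compactly generated triangulated category whose subcategory $\T^c$ of compact objects is
countable, and let $\Ph$ be its phantom ideal. Then $\T^c$ determines the quotient $\T/\Ph$, and it determines
$\Ph$ as a bimodule over this quotient. This is due to Margolis \cite{Ma}, Christensen and Strickland
\cite{CS}, Neeman \cite{Ne} and Beligiannis \cite{Be}. What remains unknown is how the two pieces are put
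together. Margolis conjectured in \cite[Chapter 2]{Ma} that if $\T^c$ is the category of finite spectra, then
$\T$ is the stable homotopy category. His formulation includes the smash product; a formulation for
triangulated categories is discussed in \cite[Section 7.2]{CNS}. Schwede and Shipley \cite{SS} and
Schwede \cite{Sc} proved uniqueness theorems for categories which have a model. Canonaco, Neeman and Stellari
\cite{CNS} studied the passage from $\T^c$ to $\T$ for weakly approximable categories, again in the presence
of enhancements. Without enhancements, the completions of Krause \cite{Kr2} and Neeman \cite{Ne2} recover
certain subcategories of bounded objects, on which the phantom ideal vanishes.

We go beyond the quotient $\T/\Ph$ in two ways. We prove the conjecture for subcategories which contain
nonzero phantom morphisms, and we show that $\T^c$ does not determine $\T$ in general.
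The contents are as follows.

In Section 2, we recall what is known about the phantom ideal, and we introduce a module which is used in
both counterexamples.

In Section 3, we assume only that $\T^c$ is triangle equivalent to the category of finite spectra.
Let $I$ be the Brown--Comenetz dual of the sphere.

\medskip\noindent
{\bf Theorem A.} {\it Let $E$ be a spectrum with countable homotopy groups such that $E\wedge I=0$, for example
$H\Z$, $H\mathbb{F}_p$ or a Morava $K$-theory. Then the $E$-local objects of $\T$ whose $E$-homology is a
countable torsion group form a category triangle equivalent to the corresponding category of spectra.
The same is true of the bounded below objects with countable torsion homotopy groups.}

\medskip\noindent
The idea is to write these categories as Verdier quotients of a triangulated subcategory without phantom
morphisms. A phantom morphism then becomes a fraction of two morphisms which finite spectra can detect.

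In Section 4, we show that such a result cannot hold for formal reasons.

\medskip\noindent
{\bf Theorem B.} {\it There are dg $\Q$-algebras $A_0,A_1,\dots,A_\infty$, with countable cohomology
concentrated in degrees $-1$ and $0$, such that the categories $\D(A_n)^c$ are all triangle equivalent, while no
two of the categories $\D(A_n)$ are equivalent, even as abstract categories.}

\medskip\noindent
Like the derived category of any connective dg algebra, each $\D(A_n)$ is approximable. The algebras are obtained by deforming
a field along a product of derivations. This device is due to Rizzardo and Van den Bergh \cite{RV}, who used it to
construct non-unique enhancements. What is new here is that the phantom ideal detects the deformation in the homotopy category.

In Section 5, we treat the smash product. The results of \cite{CS} hold for all monogenic Brown categories in
the sense of \cite{HPS}, and Margolis' conjecture is a special case of the statement that such a category is
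determined by its finite objects. That statement is false.

\medskip\noindent
{\bf Theorem C.} {\it There are two $E_\infty$-rings with countable homotopy groups whose categories of compact
modules are equivalent as tensor triangulated categories, while their homotopy categories of all modules are not.}

\medskip
We do not settle Margolis' conjecture itself. Theorem A does not cover spectra with uncountable or non-torsion homology,
or spectra such as $I$, and it makes no claim about smash products.

\section{Preliminaries}

\subsection{The phantom ideal}

Let $\T$ be a compactly generated triangulated category with suspension $\Sigma$. We write $\Mod\T^c$ for the
category of contravariant additive functors from $\T^c$ to abelian groups, and
$$h:\T\ra\Mod\T^c,\qquad hX=\T(-,X)|_{\T^c}.$$
A morphism $f$ is \emph{phantom} if $hf=0$. In the language of \cite{ZH}, the phantom morphisms form the ideal
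$\Ph(\mathbb{F})$, where $\mathbb{F}$ is the subfunctor of $\T(-,\Sigma-)$ given by the pure triangles.
We say that $\T^c$ is \emph{countable} if it has countably many isomorphism classes and countable morphism groups.

\begin{proposition}\label{2.1}
{\rm (\cite{Ne}; see also \cite{Be,CS})} Let $\T^c$ be countable.
\begin{enumerate}
\item[(1)] Every cohomological functor in $\Mod\T^c$ has projective dimension at most one and is isomorphic to
some $hX$. The functor $h$ is full.
\item[(2)] For $X,Y\in\T$ there is an exact sequence
$$0\ra\Ext^1(h\Sigma X,hY)\ra\T(X,Y)\ra\Hom(hX,hY)\ra0 .$$
In particular, the vanishing of $\T(X,Y)$ depends only on $hX$ and $hY$.
\end{enumerate}
\end{proposition}

A covariant homological functor $G$ on $\T^c$ is flat. Hence $X\mapsto hX\otimes_{\T^c}G$ is a homological functor on $\T$
which preserves coproducts and extends $G$; see \cite[Section 2]{Kr}. By construction it factors through $h$.

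\subsection{Eventually constant sequences}

Let $K$ be a field, and let $R\subseteq K^{\mathbb{N}}$ be the ring of eventually constant sequences. It is von Neumann
regular. If $K$ is countable, then $R$ is countable and hence hereditary. Let $\ep_k\in R$ be the idempotent supported at $k$.
For $c\in K$ transcendental over the prime field, we put
$$\gamma=(c^k)_{k\geq0},\qquad M_j=R+R\gamma+\dots+R\gamma^j\subseteq K^{\mathbb{N}},\qquad M=M_1.$$

\begin{lemma}\label{2.2}
\begin{enumerate}
\item[]
\item[(1)] There is a projective resolution
$0\ra\bigoplus_k\ep_kR\ra R^2\ra M\ra0$, with maps $\ep_k\mapsto\ep_k(c^k,-1)$ and $(r,s)\mapsto r+s\gamma$.
\item[(2)] Let $i,j\geq0$ and $0\neq\lambda\in K$. No element of $M_j$ is eventually equal to $(\lambda kc^{ik})_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $r+s\gamma=0$ with $r,s\in R$, then $r$ and $s$ are eventually zero, because $\gamma$ is not eventually constant.
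The assertion follows.

(2) We may assume $j\geq i$. Let $\sigma$ be the shift of sequences. The operator $\prod_{l=0}^j(\sigma-c^l)$ sends $M_j$ to
eventually zero sequences. It sends $(kc^{ik})_k$ to $c^i\prod_{l\neq i}(c^i-c^l)\cdot\gamma^i$, which has no zero term.
\end{proof}

\section{Uniqueness for spectra of countable type}

Let $\Sp$ be the stable homotopy category, $S$ the sphere spectrum and $\F=\Sp^c$ the category of finite spectra.
Throughout this section, $\T$ is a compactly generated triangulated category with a triangle equivalence $\T^c\simeq\F$,
which we treat as an identification. Both $\Sp$ and $\T$ then have a functor $h$ to $\Mod\F$, and Proposition \ref{2.1}
applies to both. For $X\in\T$ we put $\pi_iX=\T(\Sigma^iS,X)$.

Let $\K_\T\subseteq\T$ be the full subcategory of objects all of whose homotopy groups are finite. No boundedness is
required. It is a triangulated subcategory, and $hZ$ takes finite values for $Z\in\K_\T$.

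\begin{lemma}\label{3.1}
For $X\in\T$ and $Z\in\K_\T$, the map $\T(X,Z)\ra\Hom(hX,hZ)$ is bijective.
\end{lemma}

\begin{proof}
This is the usual argument with character duals, as in \cite{CS}. Write $(-)^\vee=\Hom(-,\Q/\Z)$. The functor $G=(hZ)^\vee$ is
homological, and $hZ\cong G^\vee$ by finiteness. So $\Hom(hX,hZ)\cong(hX\otimes_\F G)^\vee$ is cohomological in $X$ and sends
coproducts to products. The map in question is bijective for compact $X$, and hence for all $X$.
\end{proof}

By Lemma \ref{3.1} and Proposition \ref{2.1}(1), the functor $h$ identifies both $\K_\Sp$ and $\K_\T$ with the category of cohomological
functors on $\F$ with finite values. We get an equivalence
$$\Psi:\K_\Sp\ra\K_\T\quad\mbox{with}\quad h\Psi\cong h,$$
and it commutes with $\Sigma$.

\begin{proposition}\label{3.2}
$\Psi$ is a triangle equivalence.
\end{proposition}

\begin{proof}
Let $X\xra{f}Y\xra{g}Z\xra{k}\Sigma X$ be a distinguished triangle in $\K_\Sp$. Complete $\Psi f$ to a distinguished triangle
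$\Psi X\ra\Psi Y\xra{g'}Z'\xra{k'}\Sigma\Psi X$ in $\K_\T$. We identify $h\Psi$ with $h$. It suffices to find $\varphi:hZ\ra hZ'$
such that $\varphi\circ hg=hg'$ and $hk'\circ\varphi=hk$. Indeed, $\varphi$ is then invertible by the five lemma, and it
gives an isomorphism of triangles by Lemma \ref{3.1}.

Regard the values $\varphi(z)\in hZ'(u)$, for $u\in\F$ and $z:u\ra Z$, as unknowns. Additivity, naturality and the two required
identities amount to the equations
$$k'\varphi(z)=kz,\qquad\mbox{and}\qquad \sum_i\varphi(z_i)a_i=g'y\quad\mbox{whenever}\quad\sum_iz_ia_i=gy,$$
where the $a_i$ are morphisms in $\F$. Each unknown ranges over a finite set. By compactness, it is enough to solve any finite
set of these equations. After taking direct sums, we are given $a:w\ra u$ in $\F$, $z:u\ra Z$ and $y:w\ra Y$ with $za=gy$,
and we need $z':u\ra Z'$ with $z'a=g'y$ and $k'z'=kz$.

Choose a distinguished triangle $w\xra{a}u\xra{b}v\xra{c}\Sigma w$ in $\F$. By (TR3) in $\Sp$, there is $x:v\ra\Sigma X$ such that
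$$xb=kz\qquad\mbox{and}\qquad(-\Sigma f)x=(\Sigma y)c.$$
These are equations between morphisms with compact source, so they also hold in $\T$. By the second equation and (TR3) in $\T$,
there is $z':u\ra Z'$ with $z'a=g'y$ and $k'z'=xb=kz$.
\end{proof}

Let $I\in\Sp$ represent the functor $(\pi_0-)^\vee$. For the rest of this section, $E$ is a spectrum with countable homotopy groups
such that $E\wedge I=0$.

\begin{example}\label{3.3}{\rm
By a theorem of Lin \cite{Lin} and Margolis \cite{Ma74}, there are no nonzero morphisms of any degree from $H\mathbb{F}_p$ to a finite
spectrum. This gives $H\mathbb{F}_p\wedge I=0$. Since $I$ is rationally trivial, we also have $H\Z\wedge I=0$.
Moreover $K(n)\wedge I=0$ for all $n$. See \cite[Section 7]{HP} for these and further examples.}
\end{example}

The next two results take place in $\Sp$. They contain the only property of the sphere that we need beyond finiteness and connectivity.

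\begin{lemma}\label{3.4}
For $C\in\K_\Sp$ and $m\geq0$, there is a morphism $C\ra J$ in $\K_\Sp$ such that $E_*J=0$ and $\pi_iC\ra\pi_iJ$ is bijective
for $|i|\leq m$.
\end{lemma}

\begin{proof}
The function spectrum $F(C,I)$ has homotopy groups $\pi_iF(C,I)=(\pi_{-i}C)^\vee$, which are finite. Let $Y=\tau_{\geq-m}F(C,I)$ be its connective cover in degrees at least $-m$.
For $j\geq-m$ we construct $t_j\ra Y$, with $t_j\in\F\cap\K_\Sp$, whose cone $Y_j$ has $\pi_iY_j=0$ for $i<j$.
Start with $t_{-m}=0$. Given $t_j$, let $P$ be the Moore spectrum of the finite group $\pi_jY_j$, and choose
$\Sigma^jP\ra Y_j$ bijective on $\pi_j$. Let $Y_{j+1}$ be its cone and $t_{j+1}$ the fibre of $Y\ra Y_{j+1}$. Then $t_{j+1}$ is
an extension of $\Sigma^jP$ by $t_j$, so it lies in $\F\cap\K_\Sp$.

Put $t=t_{m+2}$. The morphism $t\ra F(C,I)$ is bijective on $\pi_i$ for $|i|\leq m$. By duality of finite groups, so is its adjoint
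$C\ra J:=F(t,I)$. The spectrum $J$ lies in $\K_\Sp$. It is $E$-acyclic because $J\simeq F(t,S)\wedge I$.
\end{proof}

\begin{proposition}\label{3.5}
Let $W$ be a spectrum such that $E_*W$ is a countable torsion group. Then there is an $E_*$-isomorphism $Z\ra W$ with $Z\in\K_\Sp$.
\end{proposition}

\begin{proof}
Take $W$ to be a CW spectrum. Countable subcomplexes have countable $E$-homology. So we can choose countable subcomplexes
$W_0\subseteq W_1\subseteq\cdots$ such that $E_*W_0\ra E_*W$ is onto and the kernel of $E_*W_n\ra E_*W$ vanishes in $E_*W_{n+1}$.
Their union $W'$ is countable and $E_*W'\cong E_*W$. Let $X$ be the fibre of the rationalization of $W'$.
Since $E_*W'$ is torsion, $X\ra W'$ is an $E_*$-isomorphism. If $W'$ is the union of finite subcomplexes $w_0\subseteq w_1\subseteq\cdots$,
then $X$ is the homotopy colimit of the spectra $X_n=\Sigma^{-1}w_n\wedge S/n!$, which lie in $\K_\Sp$.

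We construct a sequence $Z_0\ra Z_1\ra\cdots$ in $\K_\Sp$ and compatible $E_*$-isomorphisms $Z_n\ra X_n$ such that
\begin{equation}\label{stable}
\pi_iZ_n\ra\pi_iZ_{n+1}\ \mbox{ is bijective for }|i|\leq n.
\end{equation}
Put $Z_0=X_0$. Given $Z_n$, let $C$ be the cone of $Z_n\ra X_n\ra X_{n+1}$. Choose $C\ra J$ as in Lemma \ref{3.4} with $m=n+2$,
and let $Z_{n+1}$ be the fibre of $X_{n+1}\ra C\ra J$. Then $Z_{n+1}\in\K_\Sp$, and $Z_{n+1}\ra X_{n+1}$ is an $E_*$-isomorphism.
The octahedral axiom gives a morphism $Z_n\ra Z_{n+1}$ over $X_{n+1}$ whose cone is the fibre of $C\ra J$. This fibre has $\pi_i=0$ for
$|i|\leq n+1$, which proves (\ref{stable}).

The homotopy colimit $Z$ of the $Z_n$ lies in $\K_\Sp$ by (\ref{stable}). There is a morphism $Z\ra X$ compatible with the morphisms
$Z_n\ra X_n$, and it is an $E_*$-isomorphism.
\end{proof}

We extend $E_*$ from $\F$ to $\T$ as in Section 2.1. Let $\N_\T$ be the class of objects $N$ with $E_*N=0$. An object $Y\in\T$ is
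\emph{$E$-local} if $\T(N,Y)=0$ for all $N\in\N_\T$.

\begin{definition}\label{3.6}{\rm
We denote by $\T_E$ the triangulated subcategory of $\T$ formed by the $E$-local objects $Y$ such that $E_*Y$ is a countable torsion group.}
\end{definition}

\begin{theorem}\label{3.7}
There is a triangle equivalence $\K_\T/(\K_\T\cap\N_\T)\simeq\T_E$. Consequently there is a triangle equivalence
$$\Phi:\Sp_E\ra\T_E,$$
and $h\Phi(Y)\cong hY$ for each object $Y\in\Sp_E$.
\end{theorem}

\begin{proof}
The functor $E_*$ factors through $h$, in the same way for $\Sp$ and $\T$. By Proposition \ref{2.1}, whether an object $Y$ of
$\Sp$ or $\T$ is $E$-local depends only on $hY$. Moreover, for each morphism of $\Sp$ there is a morphism of $\T$ with the same image under $h$,
and each $hX$ with $X\in\T$ comes from a spectrum. So the following two statements pass from $\Sp$ to $\T$.
\begin{enumerate}
\item[(a)] Every object $X$ has an $E_*$-isomorphism $X\ra LX$ with $LX$ an $E$-local object \cite{Bo}.
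\item[(b)] Every object $W$ such that $E_*W$ is a countable torsion group has an $E_*$-isomorphism $Z\ra W$ with $Z\in\K_\T$
(Proposition \ref{3.5}).
\end{enumerate}
Let $\C$ be the triangulated subcategory of all $W\in\T$ as in (b). It contains $\N_\T$, $\K_\T$ and $\T_E$. Consider the triangle functors
$$\K_\T/(\K_\T\cap\N_\T)\longrightarrow\C/\N_\T\longleftarrow\T_E .$$
The right one is fully faithful by the definition of local objects, and it is dense by (a). The left one is dense by (b).
It is also fully faithful by (b) and the calculus of fractions \cite[Section 10.2]{KS}. Indeed, any $E_*$-isomorphism $W\ra Z$ with $Z\in\K_\T$
can be precomposed with an $E_*$-isomorphism whose source is in $\K_\T$. This proves the first assertion, and the equivalence sends $Z$ to $LZ$.

The triangle equivalence $\Psi$ of Proposition \ref{3.2} carries $\K_\Sp\cap\N_\Sp$ onto $\K_\T\cap\N_\T$. So it induces a triangle equivalence
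$\Phi:\Sp_E\ra\T_E$, with $\Phi(LZ)\cong L\Psi Z$ naturally in $Z\in\K_\Sp$. Finally, a lift of $h(Z\ra LZ)$ to $\T$ is an $E_*$-isomorphism
from $\Psi Z$ to an $E$-local object. Hence $hL\Psi Z\cong hLZ$.
\end{proof}

For $E=H\mathbb{F}_p$, the category $\Sp_E$ contains the $p$-completions of all bounded below spectra with countable homotopy groups.
For $E=K(n)$ with $n\geq1$, it contains the $K(n)$-localizations of all spectra with countable homotopy groups. The case $E=H\Z$ completes the
proof of Theorem A.

\begin{corollary}\label{3.8}
The bounded below objects with countable torsion homotopy groups form triangle equivalent subcategories of $\Sp$ and $\T$.
The equivalence extends the given one on finite torsion spectra, and it identifies the phantom ideals.
\end{corollary}

\begin{proof}
Take $E=H\Z$. Bounded below spectra are $H\Z$-local \cite{Bo}, so the two subcategories lie in $\Sp_E$ and $\T_E$. They correspond under $\Phi$,
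since $\Phi(Y)$ and $Y$ have isomorphic homotopy groups. A finite torsion spectrum $u$ is local and lies in $\K_\Sp$, so $\Phi(u)\cong\Psi(u)\cong u$
naturally. A morphism from a finite spectrum $v$ to a torsion object is killed by some integer $k>0$, and so factors through the finite torsion spectrum $v/k$.
Hence finite torsion spectra suffice to test whether a morphism between torsion objects is phantom.
\end{proof}

The phantom ideal in Corollary \ref{3.8} is nonzero. For example, it contains the connecting morphism
$S/p^\infty\ra\Sigma\bigoplus_nS/p^n$ of the telescope, which is nonzero since $\Z/p^\infty$ is not a summand of $\bigoplus_n\Z/p^n$.

\section{Inequivalent categories with the same compact objects}

In this section gradings are cohomological, and $\per A=\D(A)^c$. Let $K=\Q(x_1,x_2,\dots)$ and $\partial_j=\partial/\partial x_j$.
For $n\geq0$ put $K_n=\Q(x_1,\dots,x_n)$ and
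$$\mu_n(a,b,c)=\sum_{i\geq0}\partial_{n+3i+1}(a)\,\partial_{n+3i+2}(b)\,\partial_{n+3i+3}(c)\qquad(a,b,c\in K).$$
Only finitely many terms are nonzero. We also put $K_\infty=K$ and $\mu_\infty=0$. Being a sum of cup products of derivations, $\mu_n$ is a
normalized Hochschild $3$-cocycle of the $K_n$-algebra $K$.

Let $\Lambda_n$ be the graded algebra $K[\eta]/(\eta^2)$, with $|\eta|=-1$, together with the operation $m_3$ defined as follows.
For $a,b,c\in K$ we put $m_3(a,b,c)=\mu_n(a,b,c)\eta$, and $m_3$ vanishes if one of its arguments lies in $K\eta$. We put $m_j=0$ for $j\neq2,3$.
Apart from associativity, the only Stasheff identity with nonzero terms is the cocycle condition. So $\Lambda_n$ is a strictly unital $A_\infty$-algebra
over $K_n$. Choose a dg $K_n$-algebra $L_n$ quasi-isomorphic to it; see \cite{Ke} for this and for twisted complexes. We define
$$A_n=B\otimes_\Q L_n,$$
where $B$ is the ring of eventually constant sequences of rational numbers. Then $H^*A_n=R\oplus R\eta$, with $R$ as in Section 2.2.

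\subsection{The compact objects}

We first describe $\per L_n$ by twisted complexes over $\Lambda_n$. Let $P$ be a nonzero perfect module with top cohomology in degree $s$.
A basis of $H^sP$ gives a morphism $\Sigma^{-s}L_n^r\ra P$ which is bijective on $H^s$. Passing to its cone lowers the dimension of
$H^*(P\otimes^{\mathbf L}_{L_n}K)$ by $r$. By induction, $P$ is represented by a twisted complex which is minimal, that is, whose
differential has no entries in $K$.

Such a twisted complex is a finite-dimensional graded $K$-space $V$, with a chosen basis, and a differential $\eta t$, where $t$ is an
endomorphism of $V$ of degree $2$. A cochain between two of them has the form $f=f_0+\eta f_1$, where $f_0$ and $f_1$ are homogeneous matrices over $K$.
Since $m_3$ vanishes whenever a differential $\eta t$ is inserted, the operations on cochains are as follows.
\begin{enumerate}
\item[(i)] $m_1(f)=\pm\eta(tf_0-f_0t)$, and $m_2$ is multiplication of matrices over $K[\eta]/(\eta^2)$.
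\item[(ii)] $m_3(k,g,f)=\pm\eta\sum\partial k_0\cdot\partial'g_0\cdot\partial''f_0$. Here $(\partial,\partial',\partial'')$ runs through the
triples of derivations in $\mu_n$, which are applied entrywise.
\end{enumerate}
By (i), the additive category $\mathcal{P}=\per L_n$ and its suspension do not depend on $n$. The functor $f\mapsto f_0$ from $\mathcal{P}$ to
finite-dimensional graded $K[t]$-modules is full and dense, and its kernel has square zero. So $\mathcal{P}$ is a Krull--Schmidt category, and its
indecomposable objects are the shifted Jordan blocks. From now on we use only objects for which $t$ is in Jordan form. Then $t$ has rational
entries, so $\partial_jf_0$ commutes with $t$ whenever $f_0$ does.

\begin{lemma}\label{4.1}
Let $X=(V,t)\in\mathcal{P}$, and let $e$ be a $K[t]$-linear endomorphism of $V$ of degree $1$. Then $\eta e\in\End_{\mathcal{P}}(X)$ satisfies
$\eta e\circ r=0$ for every radical morphism $r:X'\ra X$.
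\end{lemma}

\begin{proof}
Let $X'=(V',t)$. No component of $r_0$ between Jordan blocks is invertible. So $qer_0$ is nilpotent, and has trace zero, for every $K[t]$-linear map
$q:V\ra V'$. Under the trace pairing, the annihilator of these maps $q$ is the image of $s\mapsto ts-st$ on $\Hom_K(V',V)$. Thus $er_0=ts-st$ for some $s$,
which we may take homogeneous. By (i), $\eta er_0$ is a coboundary.
\end{proof}

\begin{proposition}\label{4.2}
The categories $\per A_n$, for $0\leq n\leq\infty$, are triangle equivalent.
\end{proposition}

\begin{proof}
We first show that the triangulation of $\mathcal{P}$ does not depend on $n$. We use Heller's criterion \cite{He}: a sequence
\begin{equation}\label{tri}
W\xra{k}X\xra{f}Y\xra{g}\Sigma W
\end{equation}
is distinguished if and only if every representable functor turns it into a long exact sequence and the Toda bracket
$\langle k,g,f\rangle\subseteq\End(X)$ contains the identity, with the appropriate sign convention. The bracket is a coset of
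$$U=k\circ\Hom(X,W)+\Hom(Y,X)\circ f .$$
Up to a universal sign it is the Massey product. So it is represented by $m_3(k,g,f)\pm m_2(u,f)\pm m_2(k,v)$, where $u$ and $v$ are cochains bounding $kg$ and $gf$.

Let (\ref{tri}) be distinguished in $\per L_\infty$. By (i), we can use the same $u$ and $v$ for all $n$. By (ii), the brackets for $n$ and for $\infty$ differ by
$\pm\omega$, where
$$\omega=\eta e,\qquad e=\sum\partial k_0\cdot\partial'g_0\cdot\partial''f_0 .$$
The map $e$ commutes with $t$. We must show that $\omega\in U$.

The products $f_0k_0$, $k_0g_0$ and $g_0f_0$ vanish, since coboundaries are multiples of $\eta$. Applying the Leibniz rule three times, we get
$$f_0\cdot\partial k_0\cdot\partial'g_0\cdot\partial''f_0\cdot k_0=-\partial f_0\cdot\partial'k_0\cdot\partial''g_0\cdot f_0k_0=0 .$$
Hence $f\omega k=0$, and so $\omega k=kw$ for some $w\in\End(W)$.

Write $k$ as the direct sum of a radical morphism $W'\ra X'$ and an isomorphism $W''\ra X''$. Let $p\in\End(X)$ be the projection onto $X''$.
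Then $p=ks$ for some $s$, so $\omega p=kws\in U$. On the other hand $(1-p)k$ is radical, so $\omega(1-p)k=0$ by Lemma \ref{4.1}. Therefore
$\omega(1-p)$ factors through $f$, and it also lies in $U$. This proves $\omega\in U$. So the identity of $\mathcal{P}$ is a triangle equivalence
$\per L_\infty\ra\per L_n$.

Finally, $B$ is the colimit of the rings $\Q^j$ along the maps which repeat the last coordinate. Perfect derived categories commute with filtered
colimits of dg algebras. So $\per A_n$ is the colimit of the triangulated categories $(\per L_n)^j$ along the functors which repeat the last coordinate,
and this colimit does not depend on $n$.
\end{proof}

\subsection{A phantom commutator}

Fix $n$, and write $L=L_n$ and $A=A_n$. Choose a cocycle $\tilde a\in L^0$ representing each $a\in K$. Choose $u(a,b)=-u(b,a)\in L^{-1}$
with $du(a,b)=[\tilde a,\tilde b]$. By the Jacobi identity,
$$j(a,b,c)=[\tilde a,u(b,c)]+[\tilde b,u(c,a)]+[\tilde c,u(a,b)]$$
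is a cocycle. We write its class as $J(a,b,c)\eta$.

To compute it, we make these choices using an $A_\infty$-quasi-isomorphism $\Lambda_n\ra L$. This provides the $\tilde a$, and elements $\phi(a,b)$ with
$d\phi(a,b)=\tilde a\tilde b-\widetilde{ab}$, such that $\pm m_3(a,b,c)$ is the class of
$$\tilde a\phi(b,c)-\phi(ab,c)+\phi(a,bc)-\phi(a,b)\tilde c .$$
Take $u(a,b)=\phi(a,b)-\phi(b,a)$, and form the alternating sum over the permutations of $a,b,c$. The middle terms cancel because $K$ is commutative, and the
outer terms give $j(a,b,c)$. Hence $J$ is a sum of Jacobian determinants:
\begin{equation}\label{jac}
J(a,b,c)=\pm\sum_{i\geq0}\frac{\partial(a,b,c)}{\partial(x_{n+3i+1},x_{n+3i+2},x_{n+3i+3})}.
\end{equation}

Let $Z(\D(A))$ be the ring of natural endomorphisms of the identity functor of $\D(A)$. For $z$ in this ring, $z_A\in\End(A)=R$ is an eventually constant
sequence. Taking its eventual value defines a ring homomorphism $\chi:Z(\D(A))\ra K$.

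\begin{proposition}\label{4.3}
The image of $\chi$ is contained in $K_n$.
\end{proposition}

\begin{proof}
Suppose that $a=\chi(z)\notin K_n$. Then $\partial_la\neq0$ for some $l>n$. Let $b$ and $c$ be the other two variables in the triple of (\ref{jac}) which contains $x_l$.
Then $J(a,b,c)=\pm\partial_la\neq0$ and
\begin{equation}\label{pow}
J(a,b,c^k)=kc^{k-1}J(a,b,c).
\end{equation}

We realize the module $M$ of Section 2.2 for this $c$. Put $P_0=A^2$ and $P_1=\bigoplus_k\ep_kA$. The dg algebra $L$ acts on the right dg $A$-module
$P_0\oplus\Sigma P_1$ by left multiplication. Let $\iota_k$ and $\iota_k'$ be the closed operators of degree one which include the summand $\Sigma\ep_kA$ into the
first and the second copy of $A$, and which vanish on the other summands. They commute with $L$ in the graded sense, and the product of any two of them is zero.
Write $c_k=c^k$. Let $X$ be $P_0\oplus\Sigma P_1$ with the differential
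$$D=d+\sum_k(\tilde c_k\iota_k-\iota_k').$$
There is a distinguished triangle $P_1\ra P_0\ra X\ra\Sigma P_1$, and $H^*X=M\oplus M\eta$ by Lemma \ref{2.2}(1).

Let $N$ be the kernel of $H^0:\End_{\D(A)}(X)\ra\End_R(M)$. It consists of the morphisms which vanish on $P_0$, and these are the phantom endomorphisms of $X$.
So $N$ is the cokernel of
$$(M\eta)^2=\Hom(\Sigma P_0,X)\longrightarrow\Hom(\Sigma P_1,X)=K^{\mathbb{N}}\eta,$$
that is, $N\cong K^{\mathbb{N}}/(\gamma M+M)=K^{\mathbb{N}}/M_2$.

Consider the operators
$$\alpha=\tilde a+\sum_ku(a,c_k)\iota_k,\qquad\beta=\tilde b+\sum_ku(b,c_k)\iota_k .$$
We have $[D,\alpha]=\sum_k([\tilde c_k,\tilde a]+[\tilde a,\tilde c_k])\iota_k=0$, and likewise $[D,\beta]=0$. They induce multiplication by $a$ and by $b$ on $H^*X$.
Moreover,
\begin{align*}
[\alpha,\beta]&=[\tilde a,\tilde b]+\sum_k\bigl([\tilde a,u(b,c_k)]+[\tilde b,u(c_k,a)]\bigr)\iota_k,\\
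[D,u(a,b)]&=[\tilde a,\tilde b]-\sum_k[\tilde c_k,u(a,b)]\iota_k .
\end{align*}
So $[\alpha,\beta]$ is homotopic to $\sum_kj(a,b,c_k)\iota_k$. Up to sign, this is the element of $N$ given by the sequence $(J(a,b,c^k))_k$.

The ring $B$ acts centrally on $\D(A)$. Choose an idempotent $\ep\in B$, eventually equal to $1$, such that $\ep z_A=\ep a$. By naturality with respect to morphisms
$A\ra X$, the endomorphism $z_X$ acts on $H^0X$ as multiplication by $z_A$. Hence $\ep z_X-\ep\alpha\in N$.
Composition with $\beta$ on either side acts on $N$ as multiplication by $b$, because $\beta$ induces $\tilde b$ on $\Sigma P_1$ and $b$ on $H^{-1}X$.
So $\beta$ commutes with the elements of $N$. It also commutes with $\ep z_X$. Therefore $\ep[\alpha,\beta]=0$, which means that $\ep\cdot(J(a,b,c^k))_k\in M_2$.
By (\ref{pow}), this contradicts Lemma \ref{2.2}(2).
\end{proof}

We can now prove Theorem B.

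\begin{theorem}\label{4.4}
The categories $\D(A_n)^c$, for $0\leq n\leq\infty$, are countable and triangle equivalent. If $m\neq n$, then $\D(A_m)$ and $\D(A_n)$ are not equivalent as categories.
\end{theorem}

\begin{proof}
The first assertion follows from Proposition \ref{4.2} and the countability of $H^*A_n$. An equivalence between additive categories is additive, so it induces an
isomorphism of their centres. Since $A_n$ is a $K_n$-algebra, $Z(\D(A_n))$ contains the field $K_n$. By Proposition \ref{4.3}, $\chi$ embeds every subfield of
$Z(\D(A_n))$ into $K_n$. So $n$ is the largest transcendence degree over $\Q$ of a subfield of $Z(\D(A_n))$.
\end{proof}

\begin{remark}\label{4.5}{\rm
By Proposition \ref{2.1}, the categories $\D(A_n)$ have equivalent quotients by their phantom ideals, and the same groups of phantom morphisms.
The proof of Proposition \ref{4.3} uses only the objects $A$ and $X$, whose cohomology is bounded and countable. So the subcategories of such objects are already
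pairwise inequivalent, in contrast with Corollary \ref{3.8}.}
\end{remark}

\section{Inequivalent smash products}

In this section gradings are homological, and unadorned tensor products are taken over $\mathbb{F}_2$. Let $\Gamma=\mathbb{F}_2[e^{\pm1}]$ with $|e|=1$ and zero differential.
It is a commutative dg algebra, since the characteristic is two, and we regard it as an $E_\infty$-ring. Let $C$ be the $E_\infty$-ring of mod $2$ cochains on
$\mathbb{RP}^\infty$. Then $\pi_*C=\mathbb{F}_2[s]$ with $|s|=-1$, and $\pi_0(\Gamma\otimes C)=\mathbb{F}_2[x]$ with $x=es$.

Put $K=\mathbb{F}_2(x)$. Let $L$ be obtained from $\Gamma\otimes C$ by inverting the nonzero elements of $\mathbb{F}_2[x]$, and let $B$ be the ring of eventually constant
sequences in $\mathbb{F}_2$. We define two $E_\infty$-rings
$$A=B\otimes K\otimes\Gamma,\qquad A'=B\otimes L .$$
Both have the homotopy ring $R[e^{\pm1}]$, with $R$ as in Section 2.2. Let $\T$ and $\T'$ be their homotopy categories of modules, with smash product $\wedge$ and
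symmetry $\tau$. Since $R$ is countable, they are monogenic Brown categories \cite[Theorem 4.1.5]{HPS}.

\begin{lemma}\label{5.1}
$\T^c$ and $(\T')^c$ are equivalent as symmetric monoidal triangulated categories.
\end{lemma}

\begin{proof}
In both categories, $e$ identifies $\Sigma$ with the identity. All $R$-modules are flat, so $\pi_0$ is a symmetric monoidal functor to $R$-modules.
It restricts to an equivalence from the summands of finite free modules to the finitely generated projective $R$-modules. The latter form an abelian category in which
all short exact sequences split. So the former are closed under cones, and they are all the compact objects. A triangle of compact objects which is exact on homotopy
groups is a direct sum of rotations of trivial triangles, and hence is distinguished. Thus the whole structure is determined by $R$.
\end{proof}

For an object $X$ of $\T$ or $\T'$, let $D(X)$ be the cone of $1+\tau:X\wedge X\ra X\wedge X$. We consider the following property, which is invariant under symmetric monoidal
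triangle equivalences.
\begin{enumerate}
\item[(P)] For every $X$, the image of $\pi_1(X\wedge X)\ra\pi_1D(X)$ is a direct summand, as a module over the endomorphism ring $R$ of the unit.
\end{enumerate}

\begin{lemma}\label{5.2}
$\T$ has the property {\rm (P)}.
\end{lemma}

\begin{proof}
Since $A$ is an $E_\infty$-algebra over $R$, extension of scalars is a symmetric monoidal triangle functor $\D(R)\ra\T$. Let $X\in\T$ and $Y=\pi_0X$.
The module $Y$ has projective dimension at most one, so $X\cong Y\otimes_RA$. Let $G$ be the cone of $1+\tau$ on $Y\otimes_RY$ in $\D(R)$. Since $R$ is hereditary,
$G\cong H_0G\oplus\Sigma H_1G$. Now $D(X)\cong G\otimes_RA$, and the image in question is the summand $(H_0G)e$ of $\pi_1D(X)\cong(H_0G)e\oplus H_1G$.
\end{proof}

\begin{proposition}\label{5.3}
$\T'$ does not have the property {\rm (P)}.
\end{proposition}

\begin{proof}
We use the model $D(X)=S^1_+\wedge_{C_2}(X\wedge X)$, where $C_2$ acts antipodally on the circle. This makes $D$ a non-additive functor on $\T'$, and the triangle
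defining $D(X)$ is then natural. We have $D(A')=\mathbb{RP}^1_+\wedge A'$, which is free on a class $1$ of degree zero and the reduced fundamental class $\iota$ of degree one.
For $a\in R=\End(A')$ we have
\begin{equation}\label{power}
D(a)_*(1)=a^2\cdot1,\qquad D(a)_*(\iota)=a^2\iota+Q_1(a)\cdot1,
\end{equation}
where $Q_1(a)\in\pi_1A'$ is the cup-one square of $a$.

We recall the properties of $Q_1$ from \cite{May}. It is natural for maps of $E_\infty$-algebras, and it satisfies the Cartan formula $Q_1(ab)=a^2Q_1(b)+Q_1(a)b^2$.
It vanishes on commutative dg algebras, so $Q_1(e)=0$ and $Q_1(\ep_k)=0$. On cohomology classes of degree one it is $Sq^0$, so $Q_1(s)=s$. It follows that $Q_1(x)=e^2s=xe$ and
\begin{equation}\label{cup}
Q_1(\ep_kx^k)=\ep_k\,kx^{2k-1}e .
\end{equation}

Let $\gamma$ and $M$ be as in Section 2.2, with $c=x$. Realizing the resolution of Lemma \ref{2.2}(1) and taking a cone, we get $X\in\T'$ with $\pi_0X=M$.
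The image of $\pi_1(X\wedge X)$ in $\pi_1D(X)$ is the cokernel of $1+\tau$ on $(M\otimes_RM)e$. Multiplication of sequences maps this cokernel to $M_2$.
If (P) holds, then this map extends to an $R$-linear map
$$\rho:\pi_1D(X)\ra M_2,\qquad\rho\bigl((m\otimes m')e\bigr)=mm'.$$
Regard $m\in M$ as a morphism $A'\ra X$, and put $q(m)=\rho(D(m)_*\iota)\in M_2$. By (\ref{power}) and the functoriality of $D$, we have
$$q(am)=a^2q(m)+Q_1(a)e^{-1}m^2\qquad(a\in R,\ m\in M).$$
Apply this to both sides of the equality $\ep_k\cdot\gamma=(\ep_kx^k)\cdot1$ in $M$. By (\ref{cup}), we get
$$\ep_kq(\gamma)=\ep_k\bigl(x^{2k}q(1)+kx^{2k-1}\bigr)\quad\mbox{for all }k.$$
Thus $(kx^{2k-1})_k=q(\gamma)-\gamma^2q(1)$ lies in $M_4$. This contradicts Lemma \ref{2.2}(2).
\end{proof}

Lemmas \ref{5.1} and \ref{5.2} and Proposition \ref{5.3} together give Theorem C.

\begin{theorem}\label{5.4}
The monogenic Brown categories $\T$ and $\T'$ have equivalent tensor triangulated categories of finite objects, but there is no symmetric monoidal triangle
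equivalence between $\T$ and $\T'$.
\end{theorem}

By Theorems \ref{4.4} and \ref{5.4}, a proof of Margolis' conjecture, with or without smash products, has to use some special property of the sphere.
In Section 3 this property was the acyclicity of $I$. That method does not reach the phantom morphisms which factor through rational spectra, and the first case it leaves open
is the following.

\begin{question}
Let $\T$ be as in Section 3. Do the bounded below objects with finitely generated homotopy groups form triangle equivalent subcategories of $\Sp$ and $\T$?
\end{question}

\end{document}
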